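\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\L{{\mathbb L}}
\def\l{{\ell}}
\def\Zl{{\Z_\ell}}
\def\Ql{{\Q_\ell}}
\def\Fl{{{\mathbb F}_\ell}}
\def\a{{\mathfrak a}}
\def\f{{\mathfrak f}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\n{{\mathfrak n}}
\def\s{{\mathfrak s}}
\def\X{{\mathfrak X}}
\def\bP{{\mathbf P}}
\def\bY{{\mathbf Y}}
\def\ab{{\mathrm{ab}}}
\def\Pminus{{\P^1-\{0,1,\infty\}}}

\newcommand\Gal{\operatorname{Gal}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Out{\operatorname{Out}}
\newcommand\tr{\operatorname{tr}}
\newcommand\mat[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
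\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Integral Galois Lie Algebra of $\Pminus$]
{Bernoulli Numbers and the Integral Structure of the Galois Lie Algebra
of $\Pminus$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Throughout, $\l$ is a prime number and $\pi$ is the pro-$\l$ completion of the
fundamental group of $\P^1(\C)-\{0,1,\infty\}$. Write $L^\bullet\pi$ for its
lower central series. Ihara used the outer action $G_\Q\to\Out\pi$ to define
the filtration
$$
I^nG_\Q=\ker\big\{G_\Q\to\Out(\pi/L^{n+1}\pi)\big\}
$$
and the graded $\Zl$-Lie algebra
$$
\g=\bigoplus_{n>0}\g_n,\qquad \g_n=I^nG_\Q/I^{n+1}G_\Q .
$$
Hain and Matsumoto \cite{HM} proved that $\g\otimes\Ql$ is generated by
elements $s_3,s_5,s_7,\dots$, one in each odd degree $\ge3$. Brown \cite{brown}
proved that they generate it freely, and the recent proof of the
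Deligne--Drinfeld conjecture \cite{openai,willwacher} identifies $\g\otimes\Ql$
with the graded Grothendieck--Teichm\"uller Lie algebra. Our subject is $\g$
itself. We find which further generators are needed when one may not divide
by $\l$, and how far $s_3,s_5,\dots$ are from generating.

For even $m\ge2$, let $N_m$ be the absolute value of the numerator of
$\zeta(1-m)=-B_m/m$. An {\it irregular index} of $\l$ is an even integer $k$
with $2\le k\le\l-3$ and $\l\mid N_k$. Consider the following two conditions.
\begin{itemize}
\item[(V)] The prime $\l$ does not divide the class number of
$\Q(\mu_\l)^+$ (Vandiver's conjecture).
\item[(I)] If $\l$ has irregular indices, and $k_1$ is the least of them, then
it has at most $1+\frac34k_1$ of them.
\end{itemize}
Since $k_1\ge12$, condition (I) holds whenever there are at most ten irregular
indices. Hart, Harvey and Ong \cite{HHO} have shown that every prime
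$\l<2^{31}$ satisfies (V) and has at most nine.

Our main result is:

\begin{theorem}
\label{main}
Suppose that $\l<2^{31}$ or, more generally, that $\l$ satisfies {\rm(V)} and
{\rm(I)}.
\begin{enumerate}
\item The $\Zl$-Lie algebra $\g$ has a presentation with one generator $x_m$ of
degree $m$ for each odd $m\ge3$ and for each even $m$ with $\l\mid N_m$, and
one relation
$$
N_mx_m=b_m
$$
for each of these even $m$. Here $b_m$ is a Lie polynomial of degree $m$ in the
generators of lower degree, and is not divisible by $\l$.
\item The homology of $\g$ with coefficients in $\Zl$ is given by
$H_i(\g)=0$ for $i\ge2$ and
$$
H_1(\g)_m\cong
\begin{cases}
\Zl & \text{ when $m$ is odd and $\ge3$;}\cr
\Zl/N_m\Zl & \text{ when $m$ is even.}
\end{cases}
$$
\item For each odd $m\ge3$, choose $s_m\in\g_m$ that generates $H_1(\g)_m$. If
$\s$ is the Lie subalgebra generated by the $s_m$, and $v_\l$ is the $\l$-adic
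valuation, then
$$
\sum_{n>0}v_\l\big([\g_n:\s_n]\big)\frac{t^n}{1-t^n}
=\frac{1-t^2}{1-t^2-t^3}\sum_{m\text{ even}}v_\l(N_m)\,t^m .
$$
\end{enumerate}
\end{theorem}

So, for such an $\l$, each irregular index $k$ forces a new generator in every
degree $m\equiv k\bmod\l-1$, and there are no other new generators. For example,
when $\l=691$ the index $[\g_n:\s_n]$ is $691$ for $n=12,15,17,18,19$, is
$691^2$ for $n=20,21$, and is $691^4$ for $n=24$.

The question of generation over $\Zl$ comes from Ihara's discovery
\cite{ihara:arith} of a congruence modulo $691$ in degree $12$ of the stable
derivation algebra, and it is raised again in \cite{HM}. Sharifi
\cite{sharifi:rel} showed that rational freeness implies that $\g$ is free on
the $s_m$ when $\l$ is odd and regular. That case of Theorem~\ref{main} is
therefore due to him and Brown. He also showed that Greenberg's generalized
conjecture rules this out when $\l$ is irregular. McCallum and Sharifi
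\cite[\S9]{MS} obtained relations in $\g$ from non-vanishing cup products of
cyclotomic units. Sharifi \cite{sharifi:eis} verified this non-vanishing for
$\l<1000$, and so established Ihara's relation in $\g_{12}$ for $\l=691$. As far
as we know, a complete system of generators and relations has not previously
been found for any irregular prime.

With fewer hypotheses we can prove the following. The first assertion is an
effective form of the theorem of Hain and Matsumoto, with a bound that does not
depend on $\l$.

\begin{theorem}
\label{second}
\begin{enumerate}
\item For every prime $\l$, there are elements $s_m\in\g_m$, for $m\ge3$ odd,
that generate a Lie subalgebra $\s$ such that each $\g_n/\s_n$ is annihilated by
$\prod_{m=2}^n|K_{2m-2}(\Z)|^{n^2}$.
\item If $\l$ satisfies {\rm(V)}, then $\Zl/N_m\Zl$ is a quotient of
$H_1(\g)_m$ for every even $m$.
\end{enumerate}
\end{theorem}

We have not been able to remove (V) and (I) from Theorem~\ref{main}. For an
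arbitrary odd prime, the natural statement is that the torsion subgroup of
$H_1(\g)_m$ is isomorphic to $K_{2m-2}(\Z)\otimes\Zl$. This would imply that
$K_{12}(\Z)$ and $K_{16}(\Z)$ have no odd torsion (Remark~\ref{obstacle}), which
we believe to be open. Condition (I) is used only in Lemma~\ref{list}.

The proof rests on a graded Lie algebra $\h$, which we construct in
Section~\ref{model} for every odd $\l$. It is defined by generators and
relations, has the expected abelianization, and maps to $\g$. Its generators
come from a recursion of Sharifi \cite{sharifi:rel}, and its relations come from
applying the same recursion to the relations of a Galois group. By comparing
ranks, we show that $\h\to\g$ is an isomorphism if $\h$ is torsion free.

The main task is thus to exclude torsion. Sections~\ref{quadratic} and
\ref{proof} do this by showing that, modulo $\l$, the relations have leading
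words that do not overlap. This is Anick's criterion \cite{anick}, which is
familiar from Labute's theory of mild groups \cite{labute}. The quadratic parts
of the relations are described by period polynomials. A theorem of Fukaya and
Kato \cite{FK} implies that these are non-zero. The period relations then give a
dichotomy: such a polynomial has either a term of small exponent or many terms.
In both cases there is enough room to choose a leading word. The prime $2$ is
treated by a direct argument in Paragraph~\ref{two}.
\bigskip

\noindent{\it Conventions.}
Subgroups of profinite groups are closed, generation is topological, and
cohomology is continuous or \'etale. Filtrations are decreasing. The degree $n$
part of a graded module $M$ is $M_n$. We denote by $\f$ the free graded
$\Zl$-Lie algebra with one generator in each odd degree $\ge3$. The Hilbert
series of its enveloping algebra is
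$$
h(t)=\frac1{1-t^3-t^5-\cdots}=\frac{1-t^2}{1-t^2-t^3}.
$$

\section{Preliminaries on Filtered Pro-$\l$ Groups}

A {\it central filtration} of a pro-$\l$ group $\Pi$ is a filtration
$\Pi=W^1\supseteq W^2\supseteq\cdots$ that satisfies
$[W^a,W^b]\subseteq W^{a+b}$.

Suppose that $\Pi$ is generated by elements to which positive degrees have been
assigned, finitely many of each degree. Let $W^n\Pi$ be the subgroup generated
by the generators, and the iterated commutators of generators, of total degree
$\ge n$. We call this central filtration the {\it degree filtration}. The Lie
algebra $\Gr_W\Pi$ is a quotient of the free graded $\Zl$-Lie algebra on the
generators. The two are equal when $\Pi$ is free on these generators
\cite[II.3.2]{lazard}.

The following way of comparing filtrations is essentially Ihara's
\cite{ihara:arith}.

\begin{lemma}
\label{compare}
Suppose that $W^\bullet$ and $I^\bullet$ are central filtrations of $\Pi$ with
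$W^n\subseteq I^n$ for all $n$. Suppose that each $\Gr_I^n\Pi$ is a free
$\Zl$-module of finite rank, and that $\Gr_W^n\Pi$ is a quotient of a free
$\Zl$-module $\a_n$ of the same rank. Then $W^\bullet=I^\bullet$, and each
$\a_n\to\Gr_I^n\Pi$ is an isomorphism.
\end{lemma}

\begin{proof}
If $W^n=I^n$, then $\a_n\to\Gr_I^n\Pi$ is surjective, and hence bijective. So
$\Gr^n_W\Pi\to\Gr^n_I\Pi$ is injective, which means that $W^{n+1}=I^{n+1}$.
\end{proof}

In the rest of this section $\l$ is odd. Set $T=\Z_\l^\times=\Delta\times\Gamma$,
where $\Delta$ has order $\l-1$ and $\Gamma\cong\Zl$. Fix a generator $\gamma$
of $\Gamma$, and let $\chi$ be the tautological character of $T$. Note that
$\chi(\gamma)\equiv1\bmod\l$. An element $v$ of a pro-$\l$ group on which
$\Delta$ acts has {\it type $m$} if $\delta(v)=v^{\chi(\delta)^m}$ for all
$\delta\in\Delta$. This depends only on $m$ modulo $\l-1$.

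\begin{lemma}[{cf.\ \cite[\S2]{sharifi:rel}}]
\label{lift}
If $\Pi\to\Pi'$ is a $\Delta$-equivariant surjection of pro-$\l$ groups, then
every element of type $m$ of $\Pi'$ lifts to an element of type $m$ of $\Pi$.
\end{lemma}

\begin{proof}
By compactness we may take $\Pi$ to be finite, and by induction on its order we
may take the kernel to be central. The inverse image of the cyclic group
generated by the given element is then abelian and $\Delta$-stable. Apply the
idempotent of $\chi^m$ in $\Zl[\Delta]$ to any lift.
\end{proof}

Suppose that $T$ acts continuously on $\Pi$ and that $v\in\Pi$ has type $m$. The
subgroup $C$ generated by $v$ and $\gamma(v)$ is $\Delta$-stable, and every
element of $C^\ab$ has type $m$. By Lemma~\ref{lift} we can choose an element
$\partial_mv\in C$ of type $m$ with
\begin{equation}
\label{partial}
\partial_mv\equiv\gamma(v)\,v^{-\chi(\gamma)^m}\bmod[C,C].
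\end{equation}
We shall say that a central filtration $W^\bullet$ of $\Pi$ is {\it weighted} if
it is $T$-stable and $T$ acts on $\Gr_W^n\Pi$ by $\chi^n$ for all $n$.

\begin{lemma}
\label{push}
Suppose that $W^\bullet$ is weighted and that $v$ has type $m\ge1$.
\begin{enumerate}
\item If $v\in W^n$, where $n>m-(\l-1)$, then $v\in W^m$.
\item If $v\in W^m$, then $\partial_mv\in W^{m+\l-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n\not\equiv m\bmod\l-1$, then $\Gr^n_W\Pi$ has no non-zero element of type
$m$. This proves (1). If $v\in W^m$, then $[C,C]\subseteq W^{m+1}$, so that
$\partial_mv\in W^{m+1}$ by (\ref{partial}). Now apply (1) with $m+\l-1$ in
place of $m$.
\end{proof}

\section{An Integral Model of the Galois Lie Algebra}
\label{model}

\subsection{The Galois group}
Let $G$ be the Galois group over $\Q$ of the maximal pro-$\l$ extension of
$\Q(\mu_\l)$ that is unramified at all finite primes not dividing $\l$. Let $H$
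be the kernel of the cyclotomic character $\chi:G\to\Z_\l^\times$, and set
$\X=H^\ab$. We shall use the following facts.
\begin{enumerate}
\item[(a)] The outer action factors through $G$, and $I^1G=H$. Each $\g_n$ is a
free $\Zl$-module of finite rank on which $G$ acts by $\chi^n$
\cite{ihara:braid,ihara:arith}.
\item[(b)] The modules $\g_n$ and $\f_n$ have the same rank \cite{HM,brown}. In
particular, $\g_1=\g_2=0$.
\item[(c)] Suppose that $\l$ is odd and $m\ge2$. The rank $\epsilon_m$ of
$H^1(\Z[1/\l],\Zl(m))$ is $1$ when $m$ is odd and $0$ when $m$ is even, and
$$
A_m:=H^2(\Z[1/\l],\Zl(m))
$$
is finite \cite{soule}. It is isomorphic to $K_{2m-2}(\Z)\otimes\Zl$
\cite[VI.8]{weibel}. When $m$ is even, its order is the $\l$-part of $N_m$
\cite{MW}.
\end{enumerate}
We write $I^nH$ for $I^nG$ when $n\ge1$.

Until Paragraph~\ref{two}, $\l$ is odd. A lift to $G$ of a generator of
$\Z_\l^\times$ generates a complement to $H$, so that $G=H\rtimes T$. By (a),
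$I^\bullet H$ is a weighted filtration. Set $G'=H\rtimes\Gamma$ and
$\Lambda=\Zl[[\Gamma]]$. The pro-$\l$ group $G'$ is finitely presented, and its
cohomology with coefficients in $\Fl$ is that of $\Z[1/\l,\mu_\l]$
\cite[Ch.~X]{NSW}.

Since $H^i(T,\Ql/\Zl(m))=0$ when $i>0$ and $m\neq0$, we have
$$
\Hom_T(\X,\Ql/\Zl(m))=H^1(\Z[1/\l],\Ql/\Zl(m)).
$$
By (c), the right hand side is an extension of $A_m$ by
$(\Ql/\Zl)^{\epsilon_m}$ when $m\ge2$. Dualizing, we obtain a non-canonical
isomorphism
\begin{equation}
\label{coinv}
\X(-m)_T\cong\Z_\l^{\epsilon_m}\oplus A_m,\qquad m\ge2.
\end{equation}

\subsection{Generators}
Use Lemma~\ref{lift} to choose elements $y_\alpha\in H$, of types $m_\alpha$,
whose images form a basis of $\X/(\l,\gamma-1)\X$. We normalize the types by
$2\le m_\alpha\le\l$. Let $\Phi$ be the free pro-$\l$ group on symbols $\gamma$
and $y_\alpha$. Let $\Delta$ act on it so that $\gamma$ is fixed and $y_\alpha$
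has type $m_\alpha$. Then
$$
1\to R\to\Phi\to G'\to1
$$
is a $\Delta$-equivariant minimal presentation. Let $F$ be the kernel of
$\Phi\to\Gamma$. It is a free pro-$\l$ group on which $T$ acts, and $H=F/R$. Its
abelianization is the free $\Lambda$-module on the $y_\alpha$.

For $m=m_\alpha+j(\l-1)$, where $j\ge0$, define $y_{\alpha,m}\in F$ by
$$
y_{\alpha,m_\alpha}=y_\alpha,\qquad
y_{\alpha,m+\l-1}=\partial_my_{\alpha,m}.
$$
We call $y_{\alpha,m}$ a {\it letter} of degree $m$. Its image in $F^\ab$ is
$p_my_\alpha$, where
$$
p_m=\prod_{i=1}^{j}\big(\gamma-\chi(\gamma)^{m-i(\l-1)}\big).
$$
These polynomials tend to $0$ and are congruent to $(\gamma-1)^j$ modulo $\l$.
So, as $j$ varies, they form a topological $\Zl$-basis of $\Lambda$. The letters
tend to $1$, since $\partial_m$ moves an element one step down the $\l$-central
series of $\Phi$. It follows that the letters generate $F$ freely. Let
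$W^\bullet F$ be the degree filtration. Then $W^2F=F$, and $\L:=\Gr_WF$ is the
free $\Zl$-Lie algebra on the letters. Let $W^\bullet H$ be the image of
$W^\bullet F$.

\begin{lemma}
\label{inclusion}
The filtration $W^\bullet F$ is weighted, and $W^nH\subseteq I^nH$ for all $n$.
\end{lemma}

\begin{proof}
Let $y$ be a letter of degree $m$. The group $C$ generated by $y$ and
$\gamma(y)$ is also generated by the letters $y$ and $\partial_my$, as these
generate $C^\ab$. So $[C,C]\subseteq W^{m+1}F$, and (\ref{partial}) gives
$\gamma(y)\equiv y^{\chi(\gamma)^m}\bmod W^{m+1}F$. Since $y$ has type $m$, the
first assertion follows.

Since $I^2H=H$ and $m_\alpha\le\l$, Lemma~\ref{push}(1) shows that the image of
$y_\alpha$ lies in $I^{m_\alpha}H$. By Lemma~\ref{push}(2), each letter of
degree $m$ maps into $I^mH$.
\end{proof}

\subsection{Relations}
The $\Delta$-module $R/R^\l[R,\Phi]$ is dual to $H^2(G',\Fl)$. Choose elements
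$\rho_\beta\in R$, of types $k_\beta$ with $2\le k_\beta\le\l$, that lift a
basis of it. They generate $R$ as a normal subgroup of $\Phi$. Define elements
$\rho_{\beta,m}$ of $R$ by
$$
\rho_{\beta,k_\beta}=\rho_\beta,\qquad
\rho_{\beta,m+\l-1}=\partial_m\rho_{\beta,m}.
$$
By Lemma~\ref{push}, $\rho_{\beta,m}\in W^mF$. Denote its class in $\L_m$ by
$r_{\beta,m}$, and let $\h$ be the quotient of $\L$ by the ideal generated by
all the $r_{\beta,m}$. We have graded Lie algebra homomorphisms
$$
\h\twoheadrightarrow\Gr_WH\to\g.
$$

\begin{proposition}
\label{h1}
For all $m\ge2$, $H_1(\h)_m\cong\Z_\l^{\epsilon_m}\oplus A_m$.
\end{proposition}

\begin{proof}
Let $M$ be the type $m$ part of $F^\ab$. It is the free $\Lambda$-module on the
$y_\alpha$ of type $m$. Division by $p_m$ gives an isomorphism
$$
H_1(\L)_m=p_mM/p_{m+\l-1}M\cong M/(\gamma-\chi(\gamma)^m)M,
$$
which takes the class of $r_{\beta,m}$ to that of $\rho_\beta$. The $\rho_\beta$
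of type $m$ generate the kernel of $M\to\X$ over $\Lambda$. So
$H_1(\h)_m\cong\X(-m)_T$, and the result follows from (\ref{coinv}).
\end{proof}

\subsection{Comparison with $\g$}
For each odd $m\ge3$, choose an element of $\h_m$ whose image generates a
complement to the torsion in $H_1(\h)_m$. These elements define homomorphisms
$\f\to\h\to\g$. The next result contains Theorem~\ref{second}(1) for odd $\l$.

\begin{proposition}
\label{bound}
For all $n\ge1$:
\begin{enumerate}
\item the map $\f_n\to\g_n$ is injective, and its cokernel is annihilated by
$\prod_{m=2}^n|A_m|^{n^2}$;
\item the modules $\h_n$ and $\g_n$ have the same rank;
\item $I^nH/W^nH$ is a torsion group.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $E_n=\prod_{m=2}^n|A_m|^{\lfloor n/m\rfloor}$. By Proposition~\ref{h1},
$|A_n|\,\h_n$ is contained in the sum of the image of $\f_n$ and the
$[\h_a,\h_b]$ with $a+b=n$. Since $|A_n|E_aE_b$ divides $E_n$, induction shows
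that $E_n$ annihilates the cokernel of $\f_n\to\h_n$.

Lift the image of the generator of degree $m$ of $\f$ to $W^mH$. Let $S$ be the
subgroup generated by these lifts and $S^\bullet$ its degree filtration. The
group $S\cdot W^{j+1}H$ is normal in $S\cdot W^jH$, and the quotient is
annihilated by $E_j$. So, with $E=E_1\cdots E_n$, the $E$th power of every
element of $H$ lies in $S\cdot W^{n+1}H$.

Assume, by induction, that $\f_j\to\g_j$ is injective for $j<n$. Then
$S\cap I^nH=S^n$. Since $W^{n+1}H\subseteq I^{n+1}H$, the $E$th power of every
element of $I^nH$ lies in $S^n\cdot W^{n+1}H$. This proves (3), and shows that
$E$ annihilates the cokernel of $\f_n\to\g_n$. By (b), this map is therefore
injective. As $E$ divides $\prod_{m=2}^n|A_m|^{n^2}$, we obtain (1). Finally,
$\f_n\to\h_n$ is injective with finite cokernel, which gives (2).
\end{proof}

Combining this with Lemmas~\ref{compare} and \ref{inclusion}, we obtain:

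\begin{corollary}
\label{criterion}
The homomorphism $\h\to\g$ is an isomorphism if and only if $\h$ is torsion
free. \qed
\end{corollary}

\begin{remark}
\label{obstacle}
Since $\g_1$, $\g_2$, $\g_4$ and $\g_6$ vanish, $H_1(\g)_m=\g_m$ is torsion free
when $m=7,9$. So if $\h\cong\g$, then $A_7=A_9=0$. That is, $K_{12}(\Z)$ and
$K_{16}(\Z)$ have no $\l$-torsion.
\end{remark}

\section{The Quadratic Parts of the Relations}
\label{quadratic}

In this section, $\l$ is odd and satisfies (V). Denote the restriction of $\chi$
to $\Delta$ by $\omega$. The $\omega^{-m}$-eigenspace of $H^2(G',\Fl)$ is
isomorphic to $A_m/\l$, and also to the $\omega^{1-m}$-eigenspace of the class
group of $\Q(\mu_\l)$ modulo $\l$. Condition (V) implies that this vanishes when
$m$ is odd and is cyclic when $m$ is even \cite[\S10.3]{washington}.

By (c) and (\ref{coinv}), there is therefore exactly one letter of degree $m$
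for each odd $m\ge3$ and for each even $m$ with $\l\mid N_m$, and there are no
others. Call it $x_m$. The even degrees that occur are the integers $k+j(\l-1)$,
where $k$ is an irregular index and $j\ge0$. There is exactly one relation in
each of these degrees, and there are no others. Denote it by $\rho_m$, and its
class in $\L_m$ by $r_m$. By Proposition~\ref{h1},
\begin{equation}
\label{shape}
r_m\equiv(\text{unit})\,N_mx_m\bmod[\L,\L].
\end{equation}
The reduction of $r_m$ modulo $\l$ thus has no linear term. Let $q_m$ be its
part of length two in the letters. We regard $q_m$ as an element of the free
associative $\Fl$-algebra on the letters.

\subsection{Reduction to the irregular indices}
Let $D$ be the derivation of this algebra defined by $Dx_n=x_{n+\l-1}$.

\begin{lemma}
\label{derive}
We have $q_{m+\l-1}=Dq_m$.
\end{lemma}

\begin{proof}
Since $\l$ is odd, the group $F/[F,[F,F]]$ becomes a Lie algebra $\n$, with sum
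$ab[a,b]^{-1/2}$ and with the commutator as bracket. It is the product of the
graded pieces of $\L/[\L,[\L,\L]]$, and the image of $W^nF$ is its part of
degree $\ge n$. The group $T$ acts on $\n$ by automorphisms.

Suppose that $v\in F$ has type $n\not\equiv0\bmod\l-1$. In $\n$, the difference
between $\partial_nv$ and $\gamma(v)-\chi(\gamma)^nv$ has type $n$. It is also a
multiple of $[v,\gamma(v)]$, which has type $2n$. It therefore vanishes:
\begin{equation}
\label{linear}
\partial_nv=(\gamma-\chi(\gamma)^n)v\quad\text{ in }\n.
\end{equation}
This applies to all letters and all relations. In $\n/\l$ we thus have
$\gamma(x_n)=x_n+x_{n+\l-1}$, so that $\gamma-1$ is the sum of $D$ and an
operator of degree $2(\l-1)$. We also have $\rho_{m+\l-1}=(\gamma-1)\rho_m$
there. Compare the components of degree $m+\l-1$.
\end{proof}

Now fix an irregular index $k$. Write
$$
q_k=\sum_{i\in J_k}c_i\,x_ix_{k-i}+(\text{words in two letters of even degree}),
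$$
where $J_k$ is a set of odd integers in $[3,k-3]$ and each $c_i$ is non-zero.
Since $q_k$ is a Lie element, $J_k$ is stable under $i\mapsto k-i$ and does not
contain $k/2$. The rest of this section is devoted to the proof of:

\begin{proposition}
\label{support}
The set $J_k$ is not empty. If $a$ is its least element, then
$$
a\le k/4\quad\text{ and }\quad\#J_k\ge a+1.
$$
\end{proposition}

\subsection{Cup products and period polynomials}
The link between $q_k$ and cyclotomic units is due to McCallum and Sharifi
\cite{MS}. The link with modular symbols is due to Busuioc \cite{busuioc} and
Sharifi \cite{sharifi:rec}.

Use $\zeta=e^{2\pi i/\l}$ to identify $\mu_\l$ with $\Fl$, and identify each
$\l$-unit of $\Q(\zeta)$ with its Kummer class in $H^1(G',\Fl)$. The relation
$\rho_k$ defines a functional $\tr$ on $H^2(G',\Fl)$. It is an isomorphism on
the $\omega^{-k}$-eigenspace and vanishes on the others. For $(u,v)\in\Fl^2$,
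set
$$
\phi(u,v)=\tr\big((1-\zeta^u)\cup(1-\zeta^v)\big)\quad\text{ if }uv\neq0,
$$
and $\phi(u,v)=0$ otherwise. Set $w=k-2$. Then
\begin{equation}
\label{manin}
\begin{gathered}
\phi(u,v)=\phi(-u,v)=-\phi(v,u),\qquad
\phi(tu,tv)=t^{-w}\phi(u,v)\ \ (t\neq0),\\
\phi(u,v)=\phi(u+v,v)+\phi(u,u+v).
\end{gathered}
\end{equation}
Indeed, homogeneity is Galois equivariance. The Steinberg relation shows that
$\zeta\cup(1-\zeta^u)=0$, which gives evenness. Applied to
$(1-\zeta^u)+\zeta^u(1-\zeta^v)=1-\zeta^{u+v}$, it gives the last identity when
$uv(u+v)\neq0$. The remaining cases of that identity are trivial.

For odd $i$ with $1\le i\le k-1$, set
$$
\eta_i=\prod_{u=1}^{\l-1}(1-\zeta^u)^{u^{i-1}},\qquad
e_i=\tr(\eta_i\cup\eta_{k-i}).
$$

\begin{lemma}
\label{cup}
If $3\le i\le k-3$ is odd, then $i\in J_k$ if and only if $e_i\neq0$.
\end{lemma}

\begin{proof}
Set $j=k-i$. Both conditions fail when $i=j$, so assume that $i\neq j$. The
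class of $\eta_i$ lies in the $\omega^{-i}$-eigenspace of $H^1(G',\Fl)$, and is
non-zero by (V) \cite[\S8.3]{washington}. It is therefore a non-zero multiple of
the class $x_i^\ast$ dual to the generator $x_i$. The same holds for $j$.

Map $\Phi$ onto the Heisenberg group of order $\l^3$ and exponent $\l$ by
sending $x_i,x_j$ to its generators, and the other generators of $\Phi$,
including $\gamma$, to $1$. By (\ref{partial}), this kills every letter other
than $x_i$ and $x_j$. So $\rho_k$ maps to $[x_i,x_j]^c$, where $c$ is the
coefficient of $x_ix_j$ in $q_k$. The standard formula for cup products in terms
of a minimal presentation \cite[Prop.~3.9.13]{NSW} says that
$c=\pm\tr(x_i^\ast\cup x_j^\ast)$.
\end{proof}

To a function $\psi:\Fl^2\to\Fl$ we attach the polynomial
$$
P_\psi(X,Y)=\sum_{u,v}\psi(u,v)(uX+vY)^w .
$$
Expanding, we find that $P_\phi=e_1(Y^w-X^w)+Q$, where
$$
Q(X,Y)=\sum_{i\in J_k}\binom{w}{i-1}e_i\,X^{i-1}Y^{k-i-1}.
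$$
Since $w<\l$, all coefficients in this sum are non-zero. By (\ref{manin}),
$P_\phi$ is antisymmetric, is even in each variable, and satisfies
\begin{equation}
\label{period}
P(X,Y)=P(X,Y-X)+P(X-Y,Y).
\end{equation}
The polynomial $Y^w-X^w$ has the same three properties, and hence so does $Q$.

\subsection{The theorem of Fukaya and Kato}
We follow the conventions of \cite{sharifi:lens}. For
$g=\mat abcd\in SL_2(\Z)$, the class of the geodesic $g\{0,\infty\}$ in the
homology of $X_1(\l^n)$ relative to the cusps depends only on $(c,d)$ modulo
$\l^n$. Denote it by $[c,d]$. Let $\tau$ be the involution $z\mapsto-1/\l^nz$.
Let $\bY_n$ be the $\omega^{2-k}$-eigenspace of
$H^2(\Z[1/\l,\mu_{\l^n}],\Zl(2))$.

The $\tau[c,d]$ with $c,d\neq0$ span a module that contains
$H_1(X_1(\l^n),\Zl)$. Sending $\tau[c,d]$ to the projection of
$(1-\zeta_{\l^n}^c)\cup(1-\zeta_{\l^n}^d)$ defines a homomorphism
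\cite{busuioc,sharifi:rec}
$$
\varpi_n:H_1(X_1(\l^n),\Zl)\to\bY_n .
$$
Let $\bP_n$ be the corresponding eigenspace of the quotient of
$H_1(X_1(\l^n),\Zl)^+$ by the Eisenstein ideal. This ideal contains $U_\l-1$,
where $U_\l$ acts on geodesics by $\sum_{j=0}^{\l-1}\mat1j0\l$. Let $\bP$ and
$\bY$ be the inverse limits over $n$. The characteristic ideal of $\bY$ is
generated by a Kubota--Leopoldt power series $\xi\in\Lambda$. Denote its
derivative by $\xi'$.

\begin{theorem}[Fukaya--Kato, Ohta]
\label{FK}
\begin{enumerate}
\item Each $\varpi_n$ factors through $\bP_n$, and these maps induce a
$\Lambda$-linear map $\varpi:\bP\to\bY$.
\item Sharifi's $\Lambda$-linear map $\Upsilon:\bY\to\bP$ satisfies
$\xi'\,\Upsilon\circ\varpi=\xi'$ on $\bP\otimes\Ql$.
\item The map $\Upsilon\otimes\Ql$ is an isomorphism.
\end{enumerate}
\end{theorem}

For the first two assertions, see \cite[Thms.~5.2.3 and 7.2.3]{FK}. For the
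third, see \cite{ohta}; under (V) it also follows from \cite[\S8]{WWE}. We
include a proof of the following consequence for completeness (cf.\
\cite[\S7.2]{FK}).

\begin{corollary}
\label{onto}
Under {\rm(V)}, the map $\varpi_1$ is surjective.
\end{corollary}

\begin{proof}
We have $\bY\cong\Lambda/(\xi)$ by (V), and $\xi$ is a unit multiple of a
distinguished polynomial of positive degree by the theorem of Ferrero and
Washington \cite[\S\S7.5, 10.3]{washington}. A non-constant polynomial over
$\Ql$ does not divide its derivative, so $\xi'$ does not annihilate
$\bY\otimes\Ql$.

The endomorphism $\varpi\circ\Upsilon$ of $\bY$ is multiplication by an element
$\theta$ of the local ring $\Lambda/(\xi)$. By (2) and (3), $\xi'(\theta-1)$
annihilates $\bY\otimes\Ql$. So $\theta-1$ is not a unit, and $\theta$ is a
unit. Thus $\varpi$ is surjective. So is $\bY\to\bY_1$, as corestriction is
surjective in the top degree of cohomology.
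\end{proof}

\subsection{Proof of Proposition~\ref{support}}
By Manin's presentation \cite{manin} and (\ref{manin}), the rule
$[u,v]\mapsto\phi(u,v)$ defines a functional $\phi$ on the homology of $X_1(\l)$
relative to the cusps. On $H_1(X_1(\l),\Zl)$ it equals
$\tr\circ\varpi_1\circ\tau$. By Corollary~\ref{onto} and Theorem~\ref{FK}(1),
this restriction is non-zero and is invariant under
$$
U_\l^\ast:=\tau U_\l\tau^{-1}=\sum_{j=0}^{\l-1}\mat10j1\mat\l001 .
$$
We pass from this statement in weight $2$ to one in weight $k$ by an argument in
the style of Ash and Stevens \cite{AS}.

Define $\beta(0,v)=v^{-w}$ for $v\neq0$, and $\beta(u,v)=0$ for all other pairs.
Set $\psi(u,v)=\beta(u,v)-\beta(v,u)$. Then $\beta(u,v)$ and $\beta(v,u)$ are
the values of one function on the cusps at the two ends of $[u,v]$. So $\psi$
defines a functional on the relative homology that vanishes on
$H_1(X_1(\l),\Zl)$. Moreover, $P_\psi=X^w-Y^w$.

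Suppose that $J_k$ is empty. Then $\phi'=\phi+e_1\psi$ satisfies $P_{\phi'}=0$.
Since $\phi'$ is homogeneous of degree $-w$, for every $g\in SL_2(\Z)$ we have
$$
\sum_{j=0}^{\l-1}\phi'\big(\mat10j1g\{0,\infty\}\big)
=\sum_{j\in\Fl}\phi'\big((j,1)g\big)
=-\sum_{u,v}\phi'\big((u,v)g\big)v^w .
$$
The last sum is the value of $P_{\phi'}$ at the second column of $g^{-1}$, and
so vanishes. Every divisor of degree zero on $\P^1(\Q)$ is a sum of divisors
$g\{0,\infty\}$. It follows that $\phi'\circ U_\l^\ast=0$. But on
$H_1(X_1(\l),\Zl)$ we have $\phi'\circ U^\ast_\l=\phi\circ U_\l^\ast=\phi\neq0$.
This contradiction shows that $J_k$ is not empty.

Let $a$ be the least element of $J_k$. Then $Q\neq0$, and $(XY)^{a-1}$ divides
$Q$. Setting $Z=Y-X$, we can rewrite (\ref{period}) as
$$
Q(X,Y)=Q(Z,Y)-Q(Z,X).
$$
The right hand side is divisible by $Z^{a-1}(Y-X)=Z^a$. Since $Q$ is even in
$X$, it is divisible by $(XY)^{a-1}(X^2-Y^2)^a$. Comparing degrees gives
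$4a\le k$.

The polynomial $Q(X,1)$ has $\#J_k$ terms, with exponents that are distinct
modulo $\l$, and it vanishes to order at least $a$ at $X=1$. Apply
$(X\,d/dX)^j$ for $0\le j<a$ and evaluate at $1$. If $\#J_k\le a$, the resulting
Vandermonde system forces $Q=0$. So $\#J_k\ge a+1$. \qed

\begin{remark}
When $k=12$, the proof shows that $Q$ is a non-zero multiple of
$X^2Y^2(X^2-Y^2)^3$. Thus $e_5/e_3=-9/14\equiv-50\bmod691$, in agreement with
the relation in degree $12$ found in \cite{MS,sharifi:eis}.
\end{remark}

\section{Proof of Theorem~\ref{main}}
\label{proof}

\subsection{A combinatorial lemma}
In this paragraph and the next, $\l$ is odd and satisfies (V) and (I).

\begin{lemma}
\label{list}
There is an ordered list of distinct odd integers in $[3,\l]$ with the following
properties. It meets $J_k$ for every irregular index $k$. If $u_k$ is its first
entry that lies in $J_k$, then $k-u_k$ does not occur in the list.
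\end{lemma}

\begin{proof}
We may assume that $\l$ is irregular. Set $B=\frac34k_1$. We build the list in
stages. Say that $k$ is {\it settled} if the current list meets $J_k$, and in
that case call $k-u_k$ its {\it partner}. We shall arrange that, at every stage,
no partner is in the list.

Begin with the odd integers in $[3,B)$, in increasing order. If $k$ is settled,
then $u_k=\min J_k\le k/4$ by Proposition~\ref{support}. Its partner is at least
$B$, and so is not in the list.

Suppose that some $k$ is not settled. Then $\min J_k\ge B$, so that
$\#J_k\ge B+1$ by Proposition~\ref{support}. By (I), there are at most $B$
partners so far. Choose $u\in J_k$ that is not one of them, and append it to the
list. If $k'$ becomes settled at this step, its partner $k'-u$ lies in $J_{k'}$,
which does not meet the previous list. It also differs from $u$, as
$k'/2\notin J_{k'}$. So again no partner is in the list. Repeat until every
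irregular index is settled.
\end{proof}

\subsection{The presentation}
Order the residue classes modulo $\l-1$ so that the classes of the entries of
the list are the greatest, with earlier entries greater than later ones. Order
the letters first by the class of their degree, and within a class by their
degree. Of two words of the same degree, declare the shorter to be the greater,
and compare words of equal length lexicographically. This order is compatible
with multiplication on either side.

Suppose that $m=k+j(\l-1)$, where $k$ is an irregular index. By
Lemma~\ref{derive}, $q_m=D^jq_k$. The greatest word that occurs in $r_m$ modulo
$\l$ is therefore
\begin{equation}
\label{leading}
x_{u_k+j(\l-1)}\,x_{k-u_k},
\end{equation}
which has coefficient $c_{u_k}\neq0$. These {\it leading words} have distinct
degrees. By Lemma~\ref{list}, the first letter of a leading word is never the
second letter of a leading word.

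Call a word {\it reduced} if no two consecutive letters of it form a leading
word. There are only finitely many words of each degree, so the reduced words
span the enveloping algebra of $\h/\l$. Let $H_{\rm red}(t)$, $H_{\rm let}(t)$
and $H_{\rm lead}(t)$ be the generating functions, by degree, of the reduced
words, the letters and the leading words.

Appending a letter to a reduced word produces either a non-empty reduced word,
or a reduced word followed by a leading word. Every word of either kind arises
exactly once. For the second kind, this is because leading words do not overlap.
Thus
$$
H_{\rm red}H_{\rm let}=H_{\rm red}-1+H_{\rm red}H_{\rm lead}.
$$
Since $H_{\rm let}-H_{\rm lead}=t^3+t^5+\cdots$, we get $H_{\rm red}=h$. The
Poincar\'e--Birkhoff--Witt theorem now gives the coefficientwise inequality
$$
\prod_{n>0}(1-t^n)^{-\dim\h_n/\l}\le h(t)
=\prod_{n>0}(1-t^n)^{-\operatorname{rank}\f_n}.
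$$
But $\dim\h_n/\l\ge\operatorname{rank}\h_n=\operatorname{rank}\f_n$ by
Proposition~\ref{bound}. So equality holds for all $n$, and $\h$ is torsion
free. By Corollary~\ref{criterion}, $\h\cong\g$. Together with (\ref{shape}) and
(\ref{leading}), this proves Theorem~\ref{main}(1) when $\l$ is odd.

\subsection{The case $\l=2$}
\label{two}
Every $N_m$ is odd, so we have to show that $\g\cong\f$. This will also complete
the proof of Theorem~\ref{second}(1).

By the Kronecker--Weber theorem, $G^\ab=\Z_2^\times$. So $G$ is generated by a
complex conjugation $c$ and an element $\gamma$ with $\chi(\gamma)=5$, and $H$
is the normal closure of $x_3:=c\gamma c\gamma^{-1}$. Conjugation by $c$ inverts
$x_3$. Therefore $c$ acts as $-1$ on $\X$, and $x_3$ generates $\X$ over
$\Z_2[[\gamma-1]]$. By (b), $H=I^3H$.

Suppose that $m$ is odd and that $x_m\in I^mH$ has been constructed. Set
$$
y=\gamma x_m\gamma^{-1}x_m^{-5^m},\qquad b=cx_mc^{-1}x_m .
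$$
Both lie in $I^{m+1}H$, and $b\in[H,H]$. The group $H$ acts trivially on
$I^mH/I^{m+2}H$, which is therefore a module over the abelian group $G/H$. In
this module,
$$
2y=(1+c)y=(\gamma-5^m)b=4\cdot5^m\,b .
$$
Since $\g_{m+1}$ is torsion free, $x_{m+2}:=y\,b^{-2\cdot5^m}$ lies in
$I^{m+2}H$. Its image in $\X$ is $(\gamma-5^m)x_m$.

The elements $x_3,x_5,\dots$ so constructed generate $\X$, and hence $H$. The
corresponding degree filtration is contained in $I^\bullet H$, and its
associated graded is a quotient of $\f$. Lemma~\ref{compare} and (b) give
$\f\cong\g$.

\subsection{Homology and the index}
Let $U$ be the enveloping algebra of $\g$. It is free over $\Zl$, with Hilbert
series $h(t)$. Let $V'$ and $V''$ be the free graded $\Zl$-modules on the
generators of odd and of even degree, and let $V_{\rm rel}$ be the free graded
module on the relations. The presentation gives an exact sequence of left
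$U$-modules
$$
U\otimes V_{\rm rel}\stackrel{d}{\longrightarrow}U\otimes(V'\oplus V'')
\longrightarrow U\longrightarrow\Zl\longrightarrow0,
$$
in which $d$ takes the relation of degree $m$ to an element of the form
$N_m\otimes x_m+\sum_{j<m}u_j\otimes x_j$. The composite $d''$ of $d$ with the
projection to $U\otimes V''$ is triangular, with diagonal entries $N_m$. So
$d''$ and $d$ are injective, and we have a free resolution of $\Zl$. In positive
degrees, the homology of $\g$ is therefore that of the injection
$V_{\rm rel}\to V'\oplus V''$ that takes the relation of degree $m$ to $N_mx_m$.
This proves (2).

Replacing $x_m$ by $s_m$ for odd $m$ is a triangular change of generators, which
preserves the form of the presentation. So in (3) we may assume that $s_m=x_m$.
The relations show that $\g\otimes\Ql$ is free on the $s_m$. Hence $\s$ is free
on them, and $\s_n$ has finite index in $\g_n$. Let $U'\subseteq U$ be the
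enveloping algebra of $\s$. Set
$$
a(t)=\sum_nv_\l\big([U_n:U'_n]\big)t^n,\qquad
z(t)=\sum_{m\text{ even}}v_\l(N_m)t^m .
$$
We compute $a(t)$ in two ways.

Since $d''$ is injective, $U\otimes V'$ embeds in the augmentation ideal of $U$,
with quotient the cokernel of $d''$. By triangularity, the lengths of the graded
pieces of this cokernel have generating function $h(t)z(t)$. The augmentation
ideal of $U'$ is $U'\otimes V'$. Therefore
$$
a(t)=a(t)(t^3+t^5+\cdots)+h(t)z(t),
$$
so that $a(t)=h(t)^2z(t)$.

On the other hand, choose a homogeneous basis $\{g_i\}$ of $\g$, with $g_i$ of
degree $d_i$, such that $\{\l^{a_i}g_i\}$ is a basis of $\s$. Comparing the two
Poincar\'e--Birkhoff--Witt bases, we find that
$$
a(t)=h(t)\sum_ia_i\frac{t^{d_i}}{1-t^{d_i}}
=h(t)\sum_nv_\l\big([\g_n:\s_n]\big)\frac{t^n}{1-t^n}.
$$
This proves (3). \qed

\section{Proof of Theorem~\ref{second}}

Only the second assertion remains, and we may assume that $\l$ is odd. Let $\n'$
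be the quotient of the Lie algebra $\n$ in the proof of Lemma~\ref{derive} by
the closed span of all brackets that involve a letter of even degree. By
(\ref{linear}), this span is $T$-stable.

The linear part of each $\rho_m$ involves only letters of even degree, as
$\rho_m$ has even type. So $\rho_m$ is central in $\n'$. The image of $R$ in
$\n'$ is thus the $\Lambda$-module generated by the $\rho_k$, where $k$ runs
over the irregular indices. By (\ref{linear}), it is the closed $\Zl$-span of
all the $\rho_m$. Let $H'$ be the quotient of $\n'$ by this span, regarded as a
quotient group of $H$ and given the image of $W^\bullet H$. The $r_m$ are
non-zero in $\Gr\n'$ and have distinct degrees, so
$$
\Gr_WH'=\Gr\n'\Big/\bigoplus_m\Zl\,r_m .
$$

Suppose that $m=k+j(\l-1)$. By Proposition~\ref{support}, there is some
$i\in J_k$, and the word $x_{i+j(\l-1)}x_{k-i}$ occurs in $q_m=D^jq_k$ with
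coefficient $c_i\neq0$. So $r_m$ is not divisible by $\l$ in $\Gr\n'$. It
follows that $\Gr_WH'$ is torsion free, and hence so is each $H'/W^nH'$.

By Proposition~\ref{bound}(3), the image of $I^nH$ in $H'$ is then $W^nH'$. We
obtain a surjection $\g\to\Gr_WH'$. By (\ref{shape}), the abelianization of
$\Gr_WH'$ is $\Zl/N_m\Zl$ in each even degree $m$. \qed

\end{document}
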